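\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\ls}{\ell_{\mathcal S}}
\newcommand{\rs}{\rho_{\mathcal S}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

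\title{Conditional mixing and linear response for Lozi maps at every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wormell showed that the linear response series of a Lozi map converges if the SRB measure, conditioned on the singular line, mixes exponentially, and she conjectured that it does. We prove this conjecture at every parameter of her range $0<b<\min\{a-\sqrt2,4-2a\}$. The susceptibility coefficients therefore always decay exponentially. We also show that their sum is the true derivative: SRB averages of $C^2$ observables are locally $C^{1+\alpha}$ functions of $(a,b)$. The proof is an entropy argument, in which dissipation prevents the past and the future of the singular line from resonating.
\end{abstract}

The long-run statistics of a dissipative chaotic map $f$ are described by its SRB measure $\rho$. Linear response theory asks whether they vary differentiably with the map. For a perturbation $f+\eps X\circ f$ and an observable $A$, the candidate for the derivative of $\int A\,\dd\rho$ is
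\begin{equation}\label{eq:kappa}
\sum_{n\ge0}\kappa_n,\qquad \kappa_n=\int\nabla(A\circ f^n)\cdot X\,\dd\rho .
\end{equation}
For smooth uniformly hyperbolic attractors this series converges to the derivative \cite{Ruelle97}. For tent maps the response is in general not even Lipschitz \cite{BaladiSmania,Baladi14}, because the singularities of the invariant density travel along one orbit and never average out. Ruelle \cite{Ruelle18} proposed that differentiability returns when the singularities are spread over a large enough fractal cross-section of the attractor.

A simple test of this idea is the Lozi family
\begin{equation}\label{eq:lozi}
f_{a,b}(x,y)=(1-a|x|+by,\;x),\qquad (a,b)\in\mathcal P:=\{0<b<\min\{a-\sqrt2,\,4-2a\}\}.
\end{equation}
Demers and Liverani \cite{DL} showed that its response is H\"older of every exponent below one. Wormell \cite[Theorem~2.3]{lozi} proved that the $\kappa_n$ decay exponentially, assuming a positive answer to a weighted form of the following question.
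\begin{quote}\it
Let $\rs$ be the slice of $\rho$ on the singular line $\ls=\{x=0\}$. Does $f^n_*\rs$ converge exponentially fast to a multiple of $\rho$?
\end{quote}
She called this property exponential \emph{conditional mixing}, proved it for some baker's maps, and supported it numerically for Lozi maps \cite{mix}. Whether the series \eqref{eq:kappa} is really a derivative was also examined numerically in \cite{lozi}. More recent results on response in singular settings concern discontinuous perturbations of conservative systems \cite{Can1,Can2}, skew products with contracting fibres \cite{AB}, and Bernoulli convolutions \cite{Fu}.

We answer the question positively for \emph{every} $(a,b)\in\mathcal P$, with locally uniform constants (Theorem~\ref{t:mixing}). No parameter is excluded, not even those with periodic orbits on $\ls$. This makes Wormell's theorem unconditional (Theorem~\ref{t:formal}). Our estimate allows the past and the future to be governed by different maps, and so it also gives true differentiability, with a H\"older continuous derivative (Theorem~\ref{t:response}).

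We follow a plan that B\'enard, He and Zhang \cite{BHZ} used for self-similar measures on homogeneous spaces: first show that a distribution has nearly full dimension, then finish with an $L^2$ estimate. The first step is done differently here. Its main lemma is in the spirit of Hochman's inverse theorem \cite{Hochman}, of the projection theorems of Orponen \cite{Orponen} and Wu \cite{Wu}, and of the drift argument of Benoist and Quint \cite{BQ}, but we prove it directly. The $L^2$ estimate is a form of Kaufman's energy argument \cite{Kaufman}. The slices, and the splitting of $\kappa_n$ into smooth, jump and endpoint terms, come from \cite{lozi}.

Section~\ref{s:setup} describes the map and Section~\ref{s:results} states the results. Sections~\ref{s:segments} and~\ref{s:slices} treat unstable segments and slices. Sections~\ref{s:branching}--\ref{s:saturation} contain the entropy argument, which yields conditional mixing in Section~\ref{s:mixing}. The response is studied in Section~\ref{s:response}. Two counting lemmas are proved in the Appendix.

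\section{Hyperbolic structure of the Lozi map}\label{s:setup}

Orbits of \eqref{eq:lozi} are sequences with $x_{m+1}=1-a|x_m|+bx_{m-1}$. On $\mathcal P$ we have $\sqrt2<a<2$ and $b<0.4$. The map $f=f_{a,b}$ has a mixing attractor with a trapping neighbourhood \cite{Mis}. This attractor is the closure of the unstable manifold of a fixed point, and it carries a unique SRB measure $\rho_f$ \cite{CL,Young}.

Every bounded two-sided orbit satisfies $x_m\le1/(1-b)$, hence $|x_m|\le1/((1-b)(a-1))$. On $\mathcal P$ this bound is less than $1/b$. So each point of $\mathcal P$ is the centre of a closed ball $\U\subset\mathcal P$ for which there are a number $R$ and a compact set $\M\subset\Q:=(-R,R)^2$ with
\[
R<1/b,\qquad \operatorname{supp}\rho_f\subset f\M\subset\inte\M\qquad\text{for all }f\in\U .
\]
Here we identify maps with their parameters. We fix $\U$, and let $C,c>0$ denote constants depending only on $\U$, which may change from line to line. Logarithms are in base $2$. Since $R<1/b$, there is $\delta_0>0$ such that
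\begin{equation}\label{eq:nodouble}
|x_m|,|x_{m+1}|\le\delta_0\quad\Longrightarrow\quad|x_{m-1}|>R .
\end{equation}

Call a vector $(\xi_1,\xi_2)$ \emph{unstable} if $|\xi_2|\le|\xi_1|/\sqrt2$, and \emph{stable} if $|\xi_1|\le|\xi_2|/\sqrt2$. We use the same words for segments and lines, and we measure lengths and speeds in the maximum norm. Put $\lambda=\min_\U(a-b)>\sqrt2$. Then $Df$ preserves unstable vectors, $Df^{-1}$ preserves stable vectors, and in both cases the expansion is at least $\lambda$.

To treat past and future alike, let $\iota(x,y)=(y,x)$ and, for $g\in\U$, put
\[
\check g(x,y):=\iota g^{-1}\iota(x,y)=\big((a|x|+y-1)/b,\;x\big).
\]
Let $F$ be either $f$ or $\check g$, and let $D=|\det DF|$. The \emph{symbol} of a point is the sign of $x$. For a word $w$ let $F_w$ be the corresponding composition of affine branches, and write
\[
x\circ F_w=\phi_w\,(x-\zeta_wy)+\text{const},\qquad\Lambda_w=|\phi_w|,\qquad\mu_w=D^{|w|}/\Lambda_w .
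\]
The vector $(\zeta_w,1)$ is stable, and its image under $DF_w$ is vertical of length $\mu_w$. Thus $DF_w$ expands unstable vectors by $\asymp\Lambda_w\ge\lambda^{|w|}$, and $DF_w^{-1}$ expands stable vectors by $\asymp\mu_w^{-1}\ge\lambda^{|w|}$. Both $\Lambda$ and $\mu$ are multiplicative up to bounded factors.

\begin{lemma}\label{l:linear}
\begin{enumerate}[a.]
\item $DF_w$ multiplies the difference between the slopes of two unstable vectors by $\asymp\mu_w/\Lambda_w$. Images of unstable vectors under the two different branches have slopes differing by $\asymp1$.
\item If $w\ne w'$ have longest common prefix $\bar w$, then $|\zeta_w-\zeta_{w'}|\asymp\mu_{\bar w}/\Lambda_{\bar w}$.
\item Two orbits in $\Q$ that follow $ww'$ are within $C(\mu_w+\Lambda_{w'}^{-1})$ of each other after $|w|$ steps. At that time they are also within $C\mu_w$ of the line $F_w(\{y=0\})$.
\end{enumerate}
\end{lemma}
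\begin{proof}
The difference of two slopes is the determinant of the two vectors divided by the product of their first coordinates. The two branches produce slopes of opposite signs, bounded away from zero. This gives (a), and the same argument for the inverse gives (b). For (c), write the initial difference as $\xi_1(1,0)+\xi_2(\zeta_{ww'},1)$. Then $|\xi_2|\le2R$ and $|\xi_1|\le2R/\Lambda_{ww'}$, which gives the first claim. For the second, project the initial point to $\{y=0\}$ along $(\zeta_w,1)$.
\end{proof}

The next lemma is a version of the usual growth lemma. The one after it says that, at all but boundedly many scales, the singularities have linear complexity.

\begin{lemma}\label{l:growth}
Consider words $w$ of length $k$ that are followed by orbits staying in $\Q$.
\begin{enumerate}[a.]
\item Orbits of $F$ that start in a set of diameter at most $C^{-k}$ follow at most $C2^{k/2}$ such words.
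\item For $F=f$ and orbits starting on an unstable segment $I\subset\Q$, we have $\sum\Lambda_w^{-1}\le C(2^{-ck}+|I|)$.
\item Summing over all such words, $\sum\Lambda_w^{-1}\le C$ for $F=f$, and $\sum\mu_w\le C$ for $F=\check g$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:complexity}
Given $K$ and $\theta>0$ there is $M$ such that every $f\in\U$ has a set $\RR$ of at most $M$ integers with the following property. If $I\subset\Q$ is an unstable segment and $\lfloor-\log|I|\rfloor\notin\RR$, then the zeros on $I$ of the functions $x\circ f^j$, $0\le j<K$, are covered by $2K$ intervals of length $\theta|I|$.
\end{lemma}

\section{Main results}\label{s:results}

We first recall the structure of $\rho_g$; see \cite{CL,Young} and \cite[Propositions~4.1 and~4.4, Lemma~4.5]{lozi}. Almost every point lies on a \emph{leaf}, that is, a maximal open unstable segment $I$ such that no $g^{-j}I$, $j\ge1$, meets $\ls$. There is a finite measure $\hat\sigma_g$ on the leaves with $\rho_g=\int\dd x|_I\,\dd\hat\sigma_g(I)$. It is invariant under the following operation: cut each leaf at $\ls$, apply $g$, and divide the weight of each piece by its expansion.

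Let $(1,\vartheta_I)$ be the direction of $I$. For an affine map $\gamma:J\to\R^2$ with stable velocity, the \emph{slice} $\rho_{g,\gamma}$ is the measure on the interval $J$ defined by
\begin{equation}\label{eq:slice}
\int\varphi\,\dd\rho_{g,\gamma}=\int\sum_{u:\,\gamma(u)\in I}\frac{\varphi(u)}{|\det((1,\vartheta_I),\gamma')|}\,\dd\hat\sigma_g(I).
\end{equation}
For $\gamma(u)=(x_0,u)$ this is the slice $\rho_{x_0}$ of \cite[Theorem~2.1]{lozi}, and $\rs=\rho_0$.

\begin{theorem}\label{t:mixing}
There are $C,c>0$ with the following property. Let $f,g\in\U$ and $n\ge0$. Let $\gamma^-,\gamma^+:J\to\M$ be affine, with $\gamma^-$ stable of unit speed and $\gamma^+$ unstable of speed between $2^{-cn}$ and $2^{cn}$. Then for all $A\in C^1$,
\[
\left|\int_JA\circ f^n\circ\gamma^+\,\dd\rho_{g,\gamma^-}-\rho_f(A)\,\rho_{g,\gamma^-}(J)\right|\le C2^{-cn}\|A\|_{C^1}.
\]
\end{theorem}

The support of $\rho_g$ is a definite distance from $\partial\M$. Hence the slice on any stable segment is carried by boundedly many subsegments of $\M$, a fact we use without further comment. Take $g=f$, $\gamma^-(u)=(x_0,u)$ and $\gamma^+=f\circ\gamma^-$, which is horizontal. A function $B$ of bounded variation is a superposition of indicators of intervals, so we obtain, \emph{for every $x_0$},
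\[
\left|\int (A\circ f^n)\,B\,\dd\rho_{x_0}-\rho_f(A)\,\rho_{x_0}(B)\right|\le C2^{-cn}\|A\|_{C^1}\|B\|_{BV}.
\]
This was conjectured in \cite{mix} for generic parameters and almost every $x_0$. The weighted form for $x_0=0$, which is \cite[Conjecture~2.2]{lozi}, is deduced at the end of Section~\ref{s:mixing}.

\begin{theorem}\label{t:formal}
For every $(a,b)\in\mathcal P$ there are $C,c>0$, locally uniform in $(a,b)$, such that
\[
|\kappa_n|\le C2^{-cn}\|A\|_{C^1}\|X\|_{C^2}\qquad\text{for all }A\in C^1,\ X\in C^2,\ n\ge0 .
\]
\end{theorem}

\begin{theorem}\label{t:response}
For $A\in C^1$ the function $(a,b)\mapsto\rho_{f_{a,b}}(A)$ is $C^1$ on all of $\mathcal P$. Its derivative in the direction $(\dot a,\dot b)$ is the exponentially convergent series \eqref{eq:kappa}, with $X\circ f=(-\dot a|x|+\dot by,\,0)$. On each compact subset of $\mathcal P$ there is $\alpha>0$ such that this function is $C^{1+\alpha}$ for every $A\in C^2$.
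\end{theorem}

The form $(1+y-a|x|,bx)$ used in \cite{lozi} is conjugate to \eqref{eq:lozi} by $(x,y)\mapsto(x,by)$, and the theorems carry over. In Theorem~\ref{t:response} the conjugacy adds a telescoping series to \eqref{eq:kappa}, whose sum is the average of the $b$-derivative of $A(x,by)$. Our exponents $c$ and $\alpha$ come from an argument by contradiction and are not explicit. In particular we do not reach the regularity close to $C^{1+d_s}$ suggested in \cite{lozi}, where $d_s$ is the stable dimension.

Here is the idea behind Theorem~\ref{t:mixing}. Zoom in on a point $u\in J$, iterating $\gamma^-$ backward and $\gamma^+$ forward at equal magnification. We see a slice mapped affinely into an unstable line, with some position and some scale. If this pair has full dimension, an $L^2$ estimate gives mixing. To prove that it does, compare $u$ with an independent nearby point $u'$. The new position is the old one sheared by three quantities: a digit of the scale, an old backward symbol, and an old forward symbol. When one shear dominates, either the position has full dimension or that quantity can be read off from the recent data. Since $b<1$, the three shears decay at different rates, so we can always arrange that one dominates. If the dimension were not full, we could then recover the whole past from a short window, which has too little entropy.

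\section{Decay of correlations for unstable segments}\label{s:segments}

We use the following known result.

\begin{proposition}\label{p:decay}
If $\U$ is small enough, then for $f\in\U$, $A\in C^1$, and $\varphi\in C^1$ supported in $\M$,
\[
\left|\int (A\circ f^n)\,\varphi\,\dd x\,\dd y-\rho_f(A)\int\varphi\,\dd x\,\dd y\right|\le C2^{-cn}\|A\|_{C^1}\|\varphi\|_{C^1}.
\]
\end{proposition}

For a single map this is \cite[Proposition~3.1]{lozi}, which rests on \cite{BG}. The local uniformity is the stability of the spectral gap \cite[Theorem~2.13]{DL}, obtained from \cite{KL}. We need uniformity only for uniform constants and for the continuity of the derivative in Theorem~\ref{t:response}.

Let $f,f_1\in\U$, and put $G_0=\mathrm{id}$ and $G_{j+1}=f^j\circ f_1$. Let $(\zeta_k(p),1)$ be the direction that $D_pG_k$ sends to the vertical. Let $V$ be a vector field that is smooth on each side of $\ls$; its norms are taken on each side separately. On an unstable segment of slope $\vartheta$ put
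\[
\psi_k=(V_1-\zeta_kV_2)/(1-\zeta_k\vartheta).
\]

\begin{lemma}\label{l:parts}
For an unstable segment $I\subset\M$ and $0\le k\le n$,
\[
\int_I\nabla(A\circ G_n)\cdot V\,\dd x=-\int A\circ G_n\,\dd(\mathbf 1_I\psi_k)+O(2^{-ck}\|A\|_{C^1}\|V\|_{C^1}).
\]
\end{lemma}
\begin{proof}
The vector $V-\psi_n(1,\vartheta)$ is a bounded multiple of $(\zeta_n,1)$, so it contributes $O(\lambda^{-n})$. Integrating the rest by parts gives the formula with $\psi_n$. The function $\zeta_j$ is constant on each of at most $2^j$ subintervals of $I$. By Lemma~\ref{l:linear}b, $|\zeta_{j+1}-\zeta_j|\le C(0.4/\lambda^2)^j$. So $\mathbf 1_I(\psi_{j+1}-\psi_j)$ has variation at most $C\,0.4^j\|V\|_{C^1}$. Sum over $j\ge k$.
\end{proof}

\begin{proposition}\label{p:segment}
If $f\in\U$, $\rho_f(A)=0$, and $I\subset\M$ is an unstable segment, then
\[
\left|\int_I(A\circ f^n)\,\varphi\,\dd x\right|\le C2^{-cn}\|A\|_{C^1}\|\varphi\|_{\Lip}.
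\]
\end{proposition}
\begin{proof}
By superposition we may take $\varphi=1$, and after one iteration we may assume $I\subset f\M$. Lemma~\ref{l:parts} with $k=0$ and $V=(0,1)$ shows that translating $I$ vertically by at most $\delta$ changes the integral by $O(\delta\|A\|_{C^1})$. Average over these translates and smooth the resulting density at scale $\delta^2$, with a further error of the same size. The new density has $C^1$ norm $O(\delta^{-3})$. Apply Proposition~\ref{p:decay} and choose $\delta^4\asymp2^{-cn}$.
\end{proof}

\section{Disintegration and slices}\label{s:slices}

In this section we drop $g\in\U$ from the notation. Stable lines of unit speed are parametrised by $y$.

\begin{proposition}\label{p:slices}
Let $\gamma$ be a stable line of unit speed.
\begin{enumerate}[a.]
\item The total masses of $\hat\sigma$ and $\rho_\gamma$ are at most $C$.
\item Suppose that $\iota\gamma$ follows the word $w$ under $\check g$ on an interval $J$. Write $g^{-|w|}\gamma=\Gamma\circ v$ on $J$, where $\Gamma$ has unit speed and $v$ is affine. Then $\rho_\gamma(E)=\mu'\rho_\Gamma(vE)$ for all $E\subset J$, with a constant $\mu'\asymp\mu_w$. In particular $\rho_\gamma(J)\le C\mu_w$.
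\item $\rho_\gamma(J)\le C|J|^c$ for every interval $J$.
\item If $\tilde\gamma$ is another such line, within $\delta$ of $\gamma$ in $C^1[-R,R]$, then for every interval $J$,
\[
\Big|\int_J\varphi\,\dd\rho_\gamma-\int_J\varphi\,\dd\rho_{\tilde\gamma}\Big|\le C\delta^c\|\varphi\|_{\Lip}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By invariance and Lemma~\ref{l:growth}b, the finite mass $|\hat\sigma|$ satisfies $|\hat\sigma|\le C2^{-ck}|\hat\sigma|+C\int|I|\,\dd\hat\sigma$. The last integral equals $1$, so taking $k$ large gives (a).

A branch of $g$ that expands a leaf by $\Lambda$ divides its weight by $\Lambda$, and multiplies the determinant in \eqref{eq:slice} by $b/\Lambda$. Hence $\rho_{g\circ\gamma}=b^{-1}\rho_\gamma$ on segments avoiding $\ls$. Iterating and reparametrising gives (b), with $\mu'=b^{-|w|}/|v'|$.

The slice is carried by points whose backward orbits stay in $\Q$ and avoid $\ls$. So (b) and Lemma~\ref{l:growth}a give $\rho_\gamma(J)\le C2^{k/2}\lambda^{-k}$ whenever $|J|\le C^{-k}$. This proves (c).

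For (d) we need the distribution of the endpoints of leaves. Let $\varphi$ be a bounded function of an endpoint, its side, and the slope of its leaf. Apply invariance $k$ times. Each resulting endpoint is either the image of an old endpoint, or the image under $g^j$ of a cut on $\ls$, for some $1\le j\le k$. Therefore
\begin{equation}\label{eq:endpoints}
\int\sum_{\partial I}\varphi\,\dd\hat\sigma=\sum_{j=1}^k\sum_\pm\int\varphi_j^\pm\,\dd\rs+O(\lambda^{-k}\|\varphi\|_\infty).
\end{equation}
Here $\varphi_j^\pm(u)$ is obtained by following the leaf through $(0,u)$, just to the right or left of that point, for $j$ steps. It is the value of $\varphi$ at the endpoint $g^j(0,u)$, divided by the expansion.

The curve $u\mapsto g^j(0,u)$ consists of at most $2^j$ unstable pieces of speed at least $b$. By \eqref{eq:endpoints} and (c), the leaves with an endpoint within $C\delta$ of $\gamma$ have mass at most $C(2^k\delta^c+\lambda^{-k})$. For a suitable $k$ this is a power of $\delta$. Any other leaf that crosses one of the two lines also crosses the other, with parameter and weight changed by $O(\delta)$. Crossings within $O(\delta)$ of $\partial J$ are controlled by (c).
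\end{proof}

\section{Branching of conditioned slices}\label{s:branching}

\subsection{Admissible sequences}

Consider a sequence $n\to\infty$ and data $f,g,\gamma^\pm,J$ as in Theorem~\ref{t:mixing}, all depending on $n$. Assume that $J$ is open and that $\gamma^+$ has speed $2^{o(n)}$. Put $\nu=\rho_{g,\gamma^-}$, and let $u\in J$ have a law $\PP\le2^{o(n)}\nu$. We pass to subsequences without comment. Write
\[
(x^+_m,x^+_{m-1})=f^m\gamma^+(u),\qquad(x^-_m,x^-_{m-1})=\check g^{\,m}\iota\gamma^-(u).
\]
We call the signs of these two sequences the forward and backward symbols. A dot denotes $\dd/\dd u$.

We measure \emph{time} by magnification. Let $m^\pm(t)$ be the first $m$ with $|\dot x_m^\pm|\ge2^{tn}$, and put
\[
X^\pm(t)=x^\pm_{m^\pm(t)},\qquad s(t)=\dot X^+(t)/\dot X^-(t).
\]
Thus $|s(t)|\asymp1$ for $t>0$. Let $W^\pm[t,t']$ be the word of symbols with indices $m^\pm(t)\le m<m^\pm(t')$, together with these two indices. Times lie in $[0,3]$. They may depend on $n$, provided they converge.

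The numbers $m^\pm(j/\sqrt n)$, $j\le3\sqrt n$, take only $2^{o(n)}$ joint values. After conditioning on the most likely one, we may assume that $m^\pm(t)/n$ converges uniformly to a non-random function. We call such a sequence \emph{admissible}. It remains admissible after conditioning on events whose probability is bounded below.

Let $D_+<1<D_-$ be the values of $D$ for $f$ and $\check g$, and put $\chi_\pm(t)=t-\lim m^\pm(t)\log D_\pm/n$. For $w=W^\pm[t,t']$ with $t>0$ we have
\[
\Lambda_w\asymp2^{(t'-t)n},\qquad\mu_w=2^{-(\chi_\pm(t')-\chi_\pm(t))n+o(n)}.
\]
The functions $\chi_\pm$ are Lipschitz, and
\begin{equation}\label{eq:slopes}
c\le\chi_-'\le1,\qquad1+c\le\chi_+'\le C .
\end{equation}
The gap between these two slopes expresses dissipation.

We write w.h.p.\ for ``with probability tending to one'', and $O_\PP(1)$ for ``bounded in probability''. Shannon entropy and mutual information are denoted by $H$ and $\MI$, and $h=\lim H/n$. We say that $Z'$ \emph{determines} $Z$ if $h(Z\mid Z')=0$. For a real variable $Z$, let $[Z]_d$ be $Z$ rounded down to a multiple of $2^{-\lfloor dn\rfloor}$. We say that $Z'$ \emph{gives $Z$ to depth $d$} if some function of $Z'$ is w.h.p.\ within $2^{-dn+o(n)}$ of $Z$. In that case $Z'$ determines $[Z]_d$. Our discrete variables take $2^{O(n)}$ values, so events of probability $o(1)$ do not affect $h$. Indices $m^\pm(t)$ have entropy $O(\log n)$, and we adjoin them to the conditioning whenever they are needed.

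Let $J_k=J_k(u)$ be the open interval of points that share the first $k$ backward symbols of $u$, and whose backward orbits stay in $\Q$ for $k$ steps. Let $\mu_k$ be the value of $\mu$ on this word, and put $\tau_k=\log|\dot x_k^-|$. Then
\begin{equation}\label{eq:gibbs}
|J_k|\le C2^{-\tau_k},\qquad\PP(J_k)\le2^{o(n)}\mu_k .
\end{equation}

\begin{lemma}\label{l:entropy}
For $t<t'$ we have $h(W^+[t,t'])\le t'-t$, and
\[
h(W^-[t,t'])=h(W^-[t,t']\mid W^-[0,t])=\chi_-(t')-\chi_-(t).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{l:growth}c, $H(w)\le\EE\log\Lambda_w+O(\log n)$ for a random forward word of length $O(n)$. Likewise $H(w)\le-\EE\log\mu_w+O(\log n)$ for a backward word. This gives the upper bounds. By \eqref{eq:gibbs}, $h(W^-[0,t'])\ge\chi_-(t')$. Subtracting $h(W^-[0,t])\le\chi_-(t)$ gives the lower bound.
\end{proof}

\subsection{Pairs of nearby points}

To \emph{couple at $k$} is to draw $u'$ conditionally independent of $u$ given $J_k$, with the same conditional law. Let $m_k$ be the least $m$ such that $x_m^+$ vanishes somewhere on $J_k$. Let $k(m)$ be the least $k$ with $m_k\ge m$. It is a stopping time for the backward symbols, so we can also couple at $k(m)$.

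\begin{proposition}\label{p:branching}
Fix any $L$.
\begin{enumerate}[a.]
\item W.h.p., uniformly in $k,m\le Ln$,
\[
\dist(u,\partial J_k)=2^{-\tau_k+o(n)},\qquad\log|\dot x^+_{m_k}|=\tau_k+o(n),\qquad|x_m^\pm|\ge2^{-o(n)}.
\]
\item Couple at a uniformly random $k\le Ln$. Then $\log|u-u'|=-\tau_k+O_\PP(1)$, and the backward symbols of $u$ and $u'$ first differ at index $k+O_\PP(1)$.
\item Couple at $k(m)$, for a uniformly random $m\le Ln$. Then $\log|u-u'|=-\tau_{k(m)}+O_\PP(1)$, and the forward symbols first differ at index $m+O_\PP(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Until the last step we couple at a uniform $k\le Ln$. Constants may depend on $L$.

\emph{Step 1: non-concentration.} Fix $K$. Let $w$ be the word of the $K$ backward symbols that follow the first $k$, and put $Z_k=\log(\mu_w/\PP(J_{k+K}\mid J_k))$. By Lemma~\ref{l:growth}c we have $\EE\,2^{Z_k}\le C$, so the positive part of $Z_k$ has bounded mean. Summing along residue classes modulo $K$ and using \eqref{eq:gibbs}, we see that the mean of $Z_k$, averaged over $k$, is at least $-C-o(1)$. So its negative part also has mean at most $C+o(1)$.

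Fix $\lambda_0\in(\sqrt2,\lambda)$. By Markov's inequality, $\PP(J_{k+K}\mid J_k)\le\lambda_0^{-K}$ outside an event of probability $C/K+o(1)$. By Lemma~\ref{l:growth}a there is $\theta_K>0$ such that an interval of length $\theta_K2^{-\tau_k}$ meets at most $C2^{K/2}$ of the intervals $J_{k+K}\subset J_k$. Hence, if $E$ is a union of at most $2K^2$ such intervals, depending only on $(k,J_k,u')$, then
\begin{equation}\label{eq:nc}
\PP(J_{k+K}\cap E\ne\emptyset)\le C/K+o(1).
\end{equation}

Take $E$ to be a neighbourhood of $\partial J_k\cup\{u'\}$. This gives (b), and also $\log\dist(u,\partial J_k)=-\tau_k+O_\PP(1)$. So for each $\eps>0$, w.h.p.\ every block of $\eps n$ indices contains a $k$ for which this error is at most $\eps n$. The $J_k$ are nested and $L$ is arbitrary, so the first claim in (a) follows. Since $x^-_m$ is affine and non-zero on $J_{m+1}$, we also get $|x_m^-|\ge2^{-o(n)}$.

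\emph{Step 2: forward cuts.} Put $\tau_k^+=\log|\dot x^+_{m_k}|$. The set $f^{m_k}\gamma^+(J_k)$ is a segment in $\M$, so $\tau_k^+\le-\log|J_k|+C$. Off an event of probability $o(1)$, which we discard, it follows that $\tau_k^+\le\tau_k+o(n)$ and $m_k=O(n)$. Since $m_k$ is non-decreasing in $k$,
\begin{equation}\label{eq:rare}
\PP(m_{k+K}\ge m_k+K^2)\le C/K+o(1).
\end{equation}
We use this twice.

First, let $E$ consist of the endpoints of the interval of points sharing $m_k+K^2$ forward symbols with $u'$. If $u$ lies in that interval and $J_{k+K}$ misses $E$, then $m_{k+K}\ge m_k+K^2$. By \eqref{eq:nc} and \eqref{eq:rare}, the forward symbols of $u$ and $u'$ first differ at index $m_k+O_\PP(1)$.

Second, apply Lemma~\ref{l:complexity} to $f^{m_k}\gamma^+(J_k)$, with $K^2$ in place of $K$ and $\theta=c\theta_K$. If $\lfloor-\log|J_k|-\tau_k^+\rfloor\notin\RR$, it provides a set $E$ as in \eqref{eq:nc} such that $J_{k+K}\cap E=\emptyset$ implies $m_{k+K}\ge m_k+K^2$. So this case has probability at most $C/K+o(1)$. Recall also that $\log|J_k|=-\tau_k+O_\PP(1)$. Hence for each $\eps>0$ there is a non-random union $\RR'$ of $O_\eps(1)$ unit intervals such that $\Delta_k:=\tau_k-\tau_k^+$ lies in $\RR'$ with probability at least $1-\eps$.

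\emph{Step 3: the increments of $m_k$.} We have $\Delta_{k+1}\le\Delta_k+C$, $\Delta_0\le o(n)$ and $\Delta_k\ge-o(n)$. Let $\Psi(0)=0$, and let $\Psi'$ equal $0$ on the $C$-neighbourhood of $\RR'$ and $1$ elsewhere. The sequence $\Psi(\Delta_k)$ can increase only when $\Delta_k\notin\RR'$, and then by at most $C$. Its total increase, and hence its total decrease, has expectation at most $C\eps n+o(n)$.

As $\eps$ is arbitrary, $\max_k|\Delta_k|=o(n)$ w.h.p., which is the second claim in (a). Consequently $k(m)=O(n)$ and $\tau_{k(m)}=\log|\dot x_m^+|+o(n)$. The function $x_m^+$ is affine and non-zero on $J_{k(m+1)}$, so $|x_m^+|\ge2^{-o(n)}$. This completes (a).

Moreover,
\[
m_{k+1}-m_k\le O_\eps(1)+C\max\{0,\Psi(\Delta_k)-\Psi(\Delta_{k+1})\},
\]
so these increments are uniformly integrable as $n\to\infty$. Enlarge the range of $k$ so that it contains every $k(m)$. Apart from the negligible case $m\le m_0=o(n)$, the law of $(k(m),u,u')$ has density at most $C(m_k-m_{k-1})$ with respect to the law of $(k,u,u')$. So quantities bounded in probability under the second law are also bounded in probability under the first. This applies in particular to $m_k-m_{k-1}$, which bounds $m_{k(m)}-m$. Now (c) follows from (b) and Step~2.
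\end{proof}

For either sign, the \emph{point} and the \emph{slope} at time $t$ are $(x_m,x_{m-1})$ and $\dot x_{m-1}/\dot x_m$, where $m=m^\pm(t)$.

\begin{lemma}\label{l:determine}
Fix a sign, and omit it from the notation.
\begin{enumerate}[a.]
\item For $0<t_0\le t\le t_1$, the word $W[t_0,t_1]$ gives the point at time $t$ to depth
\[
\min\{t_1-t,\ \chi(t)-\chi(t_0)\}.
\]
It gives the slope at time $t$, and the ratio $2^{-(t_1-t)n}\dot X(t_1)/\dot X(t)$, to depth $t-t_0+\chi(t)-\chi(t_0)$.
\item The point at time $t$, to depth $d$, determines $W[t-cd,t+d]$. The slope at time $t$, to depth $d$, determines $W[t-cd,t]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{l:linear}, since the ratio is an affine function of the slope once the word is known. For (b), iterate an approximation to the point. By Proposition~\ref{p:branching}a it has the correct symbols until the error reaches $2^{-o(n)}$. Forward this takes time $d-o(1)$, and backward at least $cd$, because the inverse map is Lipschitz. The remaining $o(n)$ symbols have entropy $o(n)$. The last claim follows from Lemma~\ref{l:linear}a.
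\end{proof}

\section{Shears and entropy}\label{s:shear}

This section is purely probabilistic. We say that $X$ is \emph{thin on $[d,d']$ given $\C$} if, for some $\sigma>0$, w.h.p.\ $[X]_{d'}$ lies in a set of at most $2^{(d'-d-\sigma)n}$ values that depends only on $(\C,[X]_d)$. Thinness survives conditioning on events whose probability is bounded below. It also survives replacing $\C$ by a variable that determines it, because $\C$ then lies w.h.p.\ in a known list of $2^{o(n)}$ values.

\begin{lemma}\label{l:thin}
Suppose $X$ is bounded and $h([X]_\eta\mid\C)<\eta$. Then there is $\sigma>0$ such that the following holds for arbitrarily small $\delta$. After conditioning on an event whose probability is bounded below, $X$ is thin given $\C$ on four intervals $[d_q,d_q+\delta]$. The $d_q$ lie in $[\sigma,\eta-\sigma]$ and are at least $\sigma$ apart.
\end{lemma}
\begin{proof}
Divide $[0,\eta]$ into blocks $[d,d+\delta]$. Define the deficiency of a block to be
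\[
\delta+n^{-1}\log\PP([X]_{d+\delta}\mid\C,[X]_d)\le\delta .
\]
The total deficiency does not depend on $\delta$, is at most $\eta$, and has mean bounded below. So for some $\sigma>0$ it exceeds $20\sigma$ with probability bounded below. In that case the blocks of deficiency greater than $\delta\sigma/\eta$ have total length at least $19\sigma$, and four of them are placed as required. Condition on the most likely choice of these four.
\end{proof}

\begin{lemma}\label{l:shear}
Let $0<2\delta<d$. Let $\C$ be discrete, and let $X=[X]_{d+\delta}$ and $Y=[Y]_\delta$ be bounded. Let $r$ be independent of them and uniform on a set of $\asymp n$ indices. Given $r$, let $(\C',X',Y')$ be a copy of $(\C,X,Y)$, coupled to it symmetrically. Suppose that there are integers $j_r(\C)$ such that:
\begin{enumerate}[(i)]
\item the map $r\mapsto j_r(\C)$ is boundedly many-to-one; w.h.p.\ its range comes within a bounded distance of every point of $[(d-\delta)n,(d+\delta)n]$; and w.h.p.\ $j_r(\C')=j_r(\C)$;
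\item $\MI(X,Y;\C'\mid r,\C)=o(n)$;
\item there are functions $\alpha,\beta,\gamma$ of $(r,\C,\C')$, with $\log|\alpha|$ and $\log|\beta|+j_r(\C)$ both $O_\PP(1)$, such that w.h.p.
\[
|Y'-Y|\le2^{-\delta n+o(n)},\qquad|X'-\alpha X-\beta Y-\gamma|\le2^{o(n)}\big(2^{-(d+\delta)n}+|\beta|2^{-\delta n}\big);
\]
\item $X$ is thin on $[d,d+\delta]$ given $\C$.
\end{enumerate}
Then $(\C,X)$ determines $Y$.
\end{lemma}

The idea is that a fluctuation of $Y$ at some scale generates a random walk preserving the law of $X$. Such a walk cannot stay in a thin set.

\begin{proof}
In this proof constants may depend on the bounds in the hypotheses. Let $\omega$ be uniform on $[0,1]$ and independent of everything else, and adjoin it to $\C$ and $\C'$. Write $Z_l$ for the cell of the grid $\omega+2^{-l}\Z$ that contains $Z$, and call $l$ its generation. Let $k$ be independent and uniform in $[0,\delta n)\cap\Z$, and put $i=k+j_r(\C)$. Define
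\[
\mathsf v=\Var(2^kY\mid k,\C,X,Y_k)\le1 .
\]
It suffices to show that $\EE\mathsf v\to0$. Indeed, for each fixed $m$, the cell $Y_{k+m}$ is then w.h.p.\ one of three cells specified by $(k,\C,X,Y_k)$. The chain rule gives $h(Y\mid\C,X)\le2\delta/m$, and $m$ is arbitrary.

\emph{Step 1: sparse sets.} By (iv) there is $\sigma>0$ such that w.h.p.
\[
\PP(X\mid\C,X_{\lfloor dn\rfloor})\ge2^{-(1-3\sigma)\delta n}.
\]
Fix an integer $m$. Let $S_l$ be the union of the cells of generation $l$ that have probability at least $2^{-(1-\sigma)m}$, conditionally on $\C$ and on their ancestor of generation $l-m$. Telescoping the conditional probabilities and applying Markov's inequality, we find that w.h.p.\ $X\in S_l$ for at least a proportion $\sigma$ of the $l\in[dn,(d+\delta)n]$.

Let $S_i^*$ be the union of the $S_l$ with $|l-i|\le C$. Let $B$ be the event that $dn\le i\le(d+\delta)n$ and $X\in S_i^*$. By (i), w.h.p.
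\begin{equation}\label{eq:B}
\PP(B\mid k,\C,X,Y)\ge c\sigma ,
\end{equation}
with $c$ independent of $m$. On the other hand, in any run of at least $2^m$ consecutive cells of generation $i$, the $2^{-i}$-neighbourhood of $S_i^*$ meets at most a proportion $C2^{-\sigma m}$ of them.

\emph{Step 2: local independence.} Fix an integer $M$, and let $\pi$ be the law of $Y_{k+M}$ given $(r,k,\C,X_{i-M},Y_k)$. We claim that
\begin{equation}\label{eq:local}
\MI(Y_{k+M};X_{i+M}\mid r,k,\C,X_{i-M},Y_k)+\MI(Y_{k+M};\C'\mid r,k,\C,X_{i+M},Y_k)\to0 .
\end{equation}
For fixed $k$ and a fixed value of $\C$, the first term sums over all integers $i$ to at most $2M\cdot M$, by the chain rule. By (i) its average over $r$ is $O(M^2/n)$. The second term is at most
\[
\MI(Y_{k+M},X_{i+2M};\C'\mid r,k,\C,X_{i+M},Y_k).
\]
For fixed $r$ this sums over $k$ to at most $M\,\MI(X,Y;\C'\mid\C)$, so its average tends to zero by (ii). This proves \eqref{eq:local}.

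Put $\E=(r,k,\C,\C')$ and $\mathcal G=(\E,X_{i+M},Y_k)$. By \eqref{eq:local} and Pinsker's inequality, the total variation distance between $\pi$ and the law of $Y_{k+M}$ given $\mathcal G$ has mean $o(1)$. By symmetry the same holds for the primed objects $\pi'$ and $\mathcal G'$.

\emph{Step 3: the random walk.} Fix $\eps>0$. Choose $K$ and an $\E$-measurable event $G$ with $\PP(B\setminus G)\le\eps+o(1)$, on which the following hold:
\begin{itemize}
\item $j_r(\C')=j_r(\C)$ and $i\ge dn$;
\item the two $O_\PP(1)$ quantities in (iii) are at most $K$ in modulus;
\item the two error bounds in (iii) are $o(2^{-k})$ and $o(2^{-i})$ respectively.
\end{itemize}
The last condition excludes only $o(n)$ of the values of $k$ and $i$ allowed in $B$.

Keeping $\E$ fixed, start from $\Omega^0=(X,Y,X',Y')$ and resample this quadruple $2N$ times, where $N=4^m$. At odd steps use its conditional law given $\mathcal G$, and at even steps its conditional law given $\mathcal G'$. Each $(\E,\Omega^l)$ has the original law.

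On $G$, the following statements hold outside an event of probability $O_{K,m}(2^{-M/2})+o(1)$. Since $\omega$ is uniform, each sample has $Y_{k+M}=Y'_{k+M}$, and so the cell $Y_k$ never changes. At an odd step $X$ moves by at most $2^{-i-M}$. At an even step the same is true of $X'$, so by (iii) the quantity $\alpha X+\beta Y$ moves by $O(2^{-i-M})$. Consequently
\begin{equation}\label{eq:walk}
2^i(X^{2N}-X^0)=\frac{2^{i-k}\beta}{\alpha}\sum_{l=1}^N2^k(Y^{2l-1}-Y^{2l})+O_{K,m}(2^{-M}).
\end{equation}
During the walk, $X$ and $X'$ move by only $O_{K,m}(2^{-i})$. Again because $\omega$ is uniform, they stay in their cells of generation $i-M$. So $\pi$ and $\pi'$ do not change. By Step~2 and successive maximal couplings, we may then replace the cells $Y^1_{k+M},Y^2_{k+M},\dots$ by variables that, given $(\E,\Omega^0)$, are independent with laws $\pi,\pi',\pi,\dots$

Let $U$ be the event that $2^k$ times the left endpoint of a $\pi$-random cell has variance at least $\eps$. On $G\cap U$, the main term of \eqref{eq:walk} is a sum of $N$ independent, identically distributed terms. They are bounded by $C_K$ and have variance at least $\eps/C_K$. By Chebyshev's inequality, the sum lies in a given interval of length $C_{K,\eps}2^m$ with probability at least $1-\eps$. By the Berry--Esseen theorem, it lies in any given unit interval with probability at most $C_{K,\eps}2^{-m}$. The sparseness of $S^*_i$ now bounds the probability that $X^{2N}\in S_i^*$. Since $\Omega^{2N}$ and $\Omega^0$ have the same law, and $U$ does not change along the walk,
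\[
\PP(B\cap U\cap G)\le\eps+C_{K,\eps}2^{-\sigma m}+O_{K,m}(2^{-M/2})+o(1).
\]
Choosing $m$ and then $M$ large, we obtain $\PP(B\cap U)\le4\eps+o(1)$.

Further conditioning reduces variance on average, and $r$ is independent of $(k,\C,X,Y)$. Hence $\EE[\mathbf 1_{U^c}\mathsf v]\le\eps+O(2^{-M})\le2\eps$ for large $M$. Together with \eqref{eq:B}, this gives
\[
c\sigma\,\EE\mathsf v\le\EE[\mathbf 1_B\mathsf v]+o(1)\le6\eps+o(1).
\]
Since $\eps$ is arbitrary, $\EE\mathsf v\to0$.
\end{proof}

\section{Saturation of position and scale}\label{s:saturation}

We return to an admissible sequence.

\subsection{The position}

\begin{proposition}\label{p:position}
There are $C_1\ge3$ and $\eta_0\in(0,1/8)$, depending only on $\U$, such that for $T\in[1/8,2]$ and $0<\eta\le\eta_0$,
\[
h\big([X^+(T)]_\eta\;\big|\;W^+[T-C_1\eta,T],\ W^-[T-C_1\eta,T+\eta],\ [s(T)]_{2\eta}\big)=\eta .
\]
\end{proposition}
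\begin{proof}
Choose $C_1$ large, and then $\eta_0$ small. Write $X^\pm=X^\pm(T)$ and
\[
\K(t_+,t_-,z)=\big(W^+[t_+,T],\ W^-[t_-,T+\eta],\ [s(T)]_z\big).
\]
We consider triples satisfying
\begin{equation}\label{eq:triples}
\eta\le t_\pm\le T-C_1\eta,\qquad2\eta\le z\le T-\max t_\pm-\eta .
\end{equation}
The conditioning in the statement is $\K_0=\K(T-C_1\eta,T-C_1\eta,2\eta)$. Suppose the proposition fails. Apply Lemma~\ref{l:thin} with $\delta\ll\sigma$, and condition on the event it provides. Then $X^+$ is thin on four intervals $[d_q,d_q+\delta]$, given any $\K$ satisfying \eqref{eq:triples}.

\medskip\noindent\emph{Claim.} For each such triple, one of the following moves leaves $h(\K,[X^+]_\eta)$ unchanged:
\begin{itemize}
\item increasing $z$ by $\delta$, in a case where $z\le T-\max t_\pm-3\eta$;
\item decreasing $t_-$ by $c\delta$;
\item decreasing $t_+$ by $c\delta$, in a case where $t_-\le t_+$.
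\end{itemize}

Granting the claim, start from $\K_0$ and make moves until \eqref{eq:triples} fails. This happens after finitely many moves, and only because some $t_\pm$ drops below $\eta$. At that stage $t_-\le2\eta$. By Lemma~\ref{l:entropy},
\[
c(T-2\eta)\le h(W^-[t_-,T])\le h(\K_0,[X^+]_\eta)\le CC_1\eta .
\]
This is false for small $\eta_0$. It remains to prove the claim.

\emph{Step 1: a dominant shear.} Define
\[
e_0(t)=T-t-z,\qquad e_\pm(t)=T-t-\chi_\pm(t)+\chi_\pm(t_\pm).
\]
These will be the exponents of the three shears when $u$ and $u'$ separate at time $t$. Their slopes lie in $[-C,-1]$. By \eqref{eq:slopes}, each pairwise difference is monotone, with slope of modulus at least $c$.

The function $\max_ie_i$ is at least $C_1\eta$ at $t=\max t_\pm$, and at most $-2\eta$ at $t=T$. So it takes each value $-d_q$ at a time in $[\max t_\pm+4\eta,\,T-c\eta]$. These four times are at least $c\sigma$ apart. With a smaller $c$, each of the three pairs of exponents can be within $c\sigma$ of each other at no more than one of these times. Hence there are $d\in\{d_q\}$, a time $t_*$, and an index $i\in\{0,+,-\}$ such that $e_i(t_*)=-d$ and the other two exponents are less than $-d-c\sigma$.

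Put $t_1=t_*-3\delta$. Since $\delta\ll\sigma$, on $[t_1,t_*+2\delta]$ we have $e_i<0$, and the other two exponents are less than $-d-2\delta$.

If $i=0$, then $z=T-t_*+d\le T-\max t_\pm-3\eta$. If $i=+$, then $e_+(t_*)\ge e_-(t_*)$, and \eqref{eq:slopes} gives $t_-\le t_+$. These are the side conditions in the claim.

We have
\[
t_1-t_\pm+\chi_\pm(t_1)-\chi_\pm(t_\pm)=T-t_\pm-e_\pm(t_1)\ge z+\eta .
\]
So by Lemma~\ref{l:determine}a, the two words give $s(t)/s(t_1)$ to depth $z+\eta$ for each $t\in[t_1,T]$. In particular, $\K$ and
\[
\C=\big(W^+[t_+,T],\ W^-[t_-,T+\eta],\ [s(t_1)]_z\big)
\]
determine each other. Define
\[
Y_\pm=x^\pm_{m^\pm(t_\pm)-1},\qquad Y_0=2^{\lfloor zn\rfloor}\big(s(t_1)-[s(t_1)]_z\big).
\]
We shall apply Lemma~\ref{l:shear} to $\C$, $[X^+]_{d+\delta}$ and $[Y_i]_\delta$. Hypothesis (iv) holds by construction.

\emph{Step 2: the coupling.} If $i\in\{0,-\}$, let $r$ be uniform between the non-random approximations to $m^-(t_*-2\delta)$ and $m^-(t_*+2\delta)$, and couple at $r$. If $i=+$, use $m^+$ instead, and couple at $k(r)$. Let $t$ be the time corresponding to the index $r$. By Proposition~\ref{p:branching}a, w.h.p.\ $u$ and $u'$ have the same forward and backward symbols up to time $t-o(1)$, and $|u-u'|\le2^{-tn+o(n)}$. Therefore w.h.p.\ they have the same $s(t_1)$ and $Y_0$, and their values of $Y_\pm$ differ by at most $2^{-\eta n}$.

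Let $\mathcal N=W^-[t,T+\eta](u')$. The point $u'$ depends on $u$ only through the interval at which we couple, and that interval is determined by $W^-[0,t]$. So Lemma~\ref{l:entropy} gives $\MI(\mathcal N;u\mid r)=o(n)$. To verify (ii), it is therefore enough to show that $(\C,\mathcal N)$ determines $\C'$. Only the forward word of $u'$ after time $t$ is in question.

Work at a time $t-o(1)$ at which $u$ and $u'$ have not yet separated. All three exponents are negative there. By Lemma~\ref{l:determine}a, $(\C,\mathcal N)$ gives each of the following to depth $T-t$: the backward points of $u$ and $u'$, the forward point of $u$, the forward slope, and the scale $s$. The forward displacement in $x$ from $u$ to $u'$ is $s$ times the backward one. So we know the forward point of $u'$ to depth $T-t$. By Lemma~\ref{l:determine}b this determines $W^+[t,T](u')$, which proves (ii).

\emph{Step 3: the linear relation.} For each sign, let $w$ and $w'$ be the words $W^\pm[t_\pm,T]$ of $u$ and $u'$. As affine functions on the plane,
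\begin{equation}\label{eq:identity}
x\circ F_{w'}=\gamma_\pm+\alpha_\pm\,x\circ F_w+\beta_\pm\,y,\qquad\alpha_\pm=\phi_{w'}/\phi_w,\quad\beta_\pm=\phi_{w'}(\zeta_w-\zeta_{w'}).
\end{equation}
Here $|\alpha_\pm|\asymp1$. If $\bar w$ is the longest common prefix of $w$ and $w'$, then Lemma~\ref{l:linear}b gives
\begin{equation}\label{eq:beta}
|\beta_\pm|\asymp2^{(T-t_\pm)n}\mu_{\bar w}/\Lambda_{\bar w}\le2^{e_\pm(t)n+o(n)}.
\end{equation}
Evaluating \eqref{eq:identity} at the point of $u$ at time $t_\pm$, we find
\[
X^\pm(u')=\gamma_\pm+\alpha_\pm X^\pm(u)+\beta_\pm Y_\pm(u)+(u'-u)\dot X^\pm(u').
\]
Eliminating $u'-u$ between the two signs gives
\[
X^+(u')=\gamma_++\alpha_+X^+(u)+\beta_+Y_++s(T)(u')\,(\Xi-\beta_-Y_-),
\]
where $\Xi=X^-(u')-\gamma_--\alpha_-X^-(u)$. Since $\Xi=(u'-u)\dot X^-(u')+\beta_-Y_-$, we have $|\Xi|\asymp|u-u'|2^{Tn}$.

The backward words extend to time $T+\eta$, so $(\C,\C')$ gives $\Xi$ to depth $\eta$. It also gives $\varrho=s(T)(u')/s(t_1)$ to depth $z+\eta$. Let $\hat\Xi$ and $\hat\varrho$ be these approximations, and put $\beta_0=\hat\varrho\,\hat\Xi\,2^{-\lfloor zn\rfloor}$. Then w.h.p.
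\[
X^+(u')=\gamma+\alpha_+X^+(u)+\beta_+Y_+-\hat\varrho\,[s(t_1)]_z\,\beta_-Y_-+\beta_0Y_0+O(2^{-\eta n+o(n)}),
\]
where $\gamma$ is a function of $(\C,\C')$. Indeed, the three errors are $|\Xi-\hat\Xi|$, $|\Xi||\varrho-\hat\varrho|\le2^{(e_0(t)-\eta)n+o(n)}$, and $|\beta_-|2^{-zn}$. We also have
\[
|\beta_0|\asymp|u-u'|2^{(T-z)n}\le2^{e_0(t)n+o(n)}.
\]
By Step~1, the two terms with index different from $i$ are less than $2^{-(d+\delta)n}$. This gives the inequalities in (iii).

Let $w_r$ be the prefix, ending at index $r$, of the forward word of $\C$ if $i=+$, and of the backward word otherwise. Define $j_r$ to be the integer part of
\[
\log(\Lambda_{w_r}/\mu_{w_r})-(T-t_\pm)n\quad\text{if }i=\pm,\qquad\log\Lambda_{w_r}+(t_-+z-T)n\quad\text{if }i=0 .
\]
Then $j_r=-e_i(t)n+o(n)$, and $cl-C\le j_{r+l}-j_r\le Cl$ for $l\ge1$. The word $w_r$ is the same for $u$ and $u'$. So (i) holds. Finally, $\log|\beta_i|+j_r=O_\PP(1)$, by \eqref{eq:beta} and parts (b) and (c) of Proposition~\ref{p:branching}. This completes (iii).

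\emph{Step 4: conclusion.} By Lemma~\ref{l:shear}, $(\K,[X^+]_\eta)$ determines $[Y_i]_\delta$. If $i=0$, it therefore determines $[s(T)]_{z+\delta}$. If $i=\pm$, then $[Y_\pm]_\delta$ and the word $W^\pm[t_\pm,T]$ give the point at time $t_\pm$ to depth $\delta$. By Lemma~\ref{l:determine}b they determine $W^\pm[t_\pm-c\delta,t_\pm]$. This proves the claim.
\end{proof}

\subsection{The scale}

\begin{proposition}\label{p:scale}
There is $\eta_1\in(0,\eta_0]$, depending only on $\U$, such that for $T\in[1/4,2]$,
\[
h\big([s(T)]_{\eta_1}\;\big|\;W^+[T-C_1\eta_1,T],\ W^-[T-C_1\eta_1,T]\big)=\eta_1 .
\]
\end{proposition}
\begin{proof}
Put $T_0=T-\eta_0$ and $T_1=T-C_1\eta_1$. By \eqref{eq:slopes} we can choose $\eta_1$ so that $\chi_-(T_1)-\chi_-(T_0)>\eta_1$. Put
\[
Z^\pm=2^{-\eta_0n}\dot X^\pm(T)/\dot X^\pm(T_0),\qquad\C(t_-)=(W^-[0,T_0],W^-[t_-,T]).
\]
We first show that
\begin{equation}\label{eq:Z}
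h([Z^-]_{\eta_1}\mid\C(T_1))=\eta_1 .
\end{equation}
If this fails, Lemma~\ref{l:thin} lets us assume that $Z^-$ is thin given $\C(T_1)$ on some interval $[d,d+\delta]$, with $\delta\ll d$.

Let $t_-\in(T_0,T_1]$, and define $t_*$ by $t_*-t_-+\chi_-(t_*)-\chi_-(t_-)=d$. Then $t_-+cd\le t_*\le T-\eta_1$. Couple at a uniform index $r$ between the approximations to $m^-(t_*\pm2\delta)$, as before. The variable
\[
Y=2^{-(t_--T_0)n}\,\dot x^-_{m^-(t_-)-1}/\dot X^-(T_0)
\]
has modulus $\asymp1$, and is the same for $u$ and $u'$. The linear part of \eqref{eq:identity} gives
\[
Z^-(u')=\alpha_-Z^-(u)+2^{-(T-t_-)n}\beta_-Y .
\]
Take $j_r=\lfloor\log(\Lambda_{w_r}/\mu_{w_r})\rfloor$. Hypotheses (i) and (iii) of Lemma~\ref{l:shear} hold as in Step~3 above. Hypothesis (ii) holds by Lemma~\ref{l:entropy}, because the new data consist only of the continuation of the backward word of $u'$. Thus $(\C(t_-),[Z^-]_{\eta_1})$ determines $[Y]_\delta$.

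Given $W^-[t_-,T]$, the ratio $Z^-/Y$ is a bi-Lipschitz function of the backward slope at time $t_-$. So that slope is determined to depth $\delta$, and Lemma~\ref{l:determine}b yields $W^-[t_--c\delta,t_-]$. Iterating, we see that $(\C(T_1),[Z^-]_{\eta_1})$ determines $W^-[T_0,T_1]$. But by Lemma~\ref{l:entropy},
\[
h(W^-[T_0,T_1]\mid\C(T_1))=\chi_-(T_1)-\chi_-(T_0)>\eta_1 .
\]
This contradiction proves \eqref{eq:Z}.

Now let $\K$ be the conditioning in Proposition~\ref{p:position} at time $T_0$, with $\eta=\eta_0$, and put $W=W^+[T_0,T]$. The pair $(\K,W)$ determines $[X^+(T_0)]_{\eta_0}$. Hence $h(W\mid\K)\ge\eta_0\ge h(W)$, that is, $\MI(W;\K)=o(n)$.

Let $\K_1$ be $\K$ with the backward symbols between times $T_0$ and $T_1$ removed. By Proposition~\ref{p:branching}a, $W^-[0,T_0]$ determines $W^+[0,T_0]$, and with it $s(T_0)$. So $\C(T_1)$ determines $\K_1$, and \eqref{eq:Z} gives $h([Z^-]_{\eta_1}\mid\K_1)=\eta_1$. Since $\K$ determines both $\K_1$ and $[Z^-]_{\eta_1}$, and $\MI(W;\K)=o(n)$, we also have
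\[
h([Z^-]_{\eta_1}\mid\K_1,W)=\eta_1 .
\]
Finally, $(\K_1,W)$ gives $s(T_0)$ and $Z^+$ to depth $\eta_1$, and $s(T)=s(T_0)Z^+/Z^-$. So we may replace $Z^-$ by $s(T)$ in the last display. As $(\K_1,W)$ determines $W^\pm[T_1,T]$, the proposition follows.
\end{proof}

\section{Decay of conditional correlations}\label{s:mixing}

\begin{proof}[Proof of Theorem~\ref{t:mixing}]
Suppose the theorem is false. Then there is a sequence of data as in Section~\ref{s:branching}, and of observables with $\|A\|_{C^1}\le1$ and $\rho_f(A)=0$, such that
\[
\left|\int_JA\circ f^n\circ\gamma^+\,\dd\nu\right|\ge2^{-o(n)}.
\]

\emph{Step 1: localisation.} Let $\eps>0$ be small compared with $\eta_1$, and put $m=\lfloor(1-\eps)n\rfloor$ and $J^*=J_{k(m)}$. If $k(m)>4n$, then $J_{4n}$ contains one of the fewer than $2^n$ zeros of $x_0^+,\dots,x^+_{m-1}$. This event has $\nu$-measure at most $C2^n\lambda^{-4n}\le C2^{-n}$. The remaining intervals $J^*$ are disjoint, and $\sum\mu_{k(m)}\le Cn$ over them by Lemma~\ref{l:growth}c. So the intervals with
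\begin{equation}\label{eq:bad}
\left|\int_{J^*}A\circ f^n\circ\gamma^+\,\dd\nu\right|\ge2^{-o(n)}\mu_{k(m)}
\end{equation}
have total $\nu$-measure at least $2^{-o(n)}$. Condition $\nu$ on their union, and then condition further to obtain an admissible sequence.

The quantity $n^{-1}\log|\dot x_m^+|$ has a non-random limit in $[1/4,2]$. By Proposition~\ref{p:branching}a we can choose times $T$ converging to this limit such that, w.h.p., $m-m^+(T)$ and $k(m)-m^-(T)$ are non-negative and $o(n)$. Put
\[
r=n-m^+(T)=\eps n+o(n),\qquad s=s(T),\qquad z=X^+(T)-sX^-(T).
\]
On $J^*$, the curves $f^{m^+(T)}\gamma^+$ and $g^{-m^-(T)}\gamma^-$ lie on lines $\Gamma^+$ and $\Gamma^-$. We parametrise these by $x$ and $y$ respectively. By Proposition~\ref{p:slices}b, \eqref{eq:bad} says that for some interval $I$,
\begin{equation}\label{eq:bad2}
\left|\int_I(A\circ f^r)(\Gamma^+(z+sv))\,\dd\rho_{g,\Gamma^-}(v)\right|\ge2^{-o(n)}.
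\end{equation}

Let $\C=(W^+[T-C_1\eta_1,T],W^-[T-C_1\eta_1,T])$. By Lemma~\ref{l:linear}, the lines $\Gamma^\pm$ are within $2^{-\eta_1n}$ of lines $\tilde\Gamma^\pm$ that depend only on $\C$. Fix a Lipschitz cutoff $\Theta$, supported in $\inte\M$ and equal to $1$ on $f\M$ for all $f\in\U$. Put
\[
\Phi=(\Theta\cdot A\circ f^r)\circ\tilde\Gamma^+,\qquad\tilde\nu=\rho_{g,\tilde\Gamma^-},\qquad\Psi(z,s)=\sup_I\left|\int_I\Phi(z+sv)\,\dd\tilde\nu(v)\right| .
\]
The functions $\Phi$ and $\Psi$ depend only on $\C$, and are $C4^r$-Lipschitz. By Proposition~\ref{p:slices}d, replacing $\Gamma^\pm$ by $\tilde\Gamma^\pm$ changes \eqref{eq:bad2} by at most $C4^r2^{-c\eta_1n}$. This is exponentially small if $\eps$ is small. So w.h.p.\ $\Psi\ge2^{-o(n)}$ on the whole grid square of side $2^{-\lfloor\eta_1n\rfloor}$ that contains $(z,s)$.

\emph{Step 2: such squares are rare.} Fix a value of $\C$. By Proposition~\ref{p:segment}, the integral of $\Phi$ over any interval is $O(2^{-cr})$. Expand the square below and integrate in $s$ first. For each interval $I$ we get
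\[
\int_{|s|\le C}\int_\R\left|\int_I\Phi(z+sv)\,\dd\tilde\nu(v)\right|^2\dd z\,\dd s\le C\iint\min\left\{1,\frac{2^{-cr}}{|v-v'|}\right\}\dd\tilde\nu(v)\,\dd\tilde\nu(v')\le C2^{-c'r},
\]
where the last step is Proposition~\ref{p:slices}c. Split $[-R,R]$ into $N$ equal intervals. Up to an error $CN^{-c}$, the function $\Psi$ is at most the sum of the moduli of the integrals over these intervals. Taking $N\asymp2^{c'r/4}$, we find that $\Psi$ has $L^1$ norm $O(2^{-c''r})$ on the bounded range of $(z,s)$.

By Markov's inequality there are at most $2^{(2\eta_1-c''\eps)n+o(n)}$ squares on which $\Psi\ge2^{-o(n)}$. Hence
\[
h([z]_{\eta_1},[s]_{\eta_1}\mid\C)\le2\eta_1-c''\eps .
\]

\emph{Step 3: the contradiction.} Proposition~\ref{p:scale} gives $h([s]_{\eta_1}\mid\C)=\eta_1$. The conditioning in Proposition~\ref{p:position}, with $\eta=\eta_1$, determines $\C$ and gives $s$ and $X^-(T)$ to depth $\eta_1$. So that proposition gives $h([z]_{\eta_1}\mid\C,[s]_{\eta_1})=\eta_1$. The joint entropy is therefore $2\eta_1$, contradicting Step~2.
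\end{proof}

The weighted statement \cite[Conjecture~2.2]{lozi} now follows, although we shall not need it. It concerns the correlation under $\rs$ of $A\circ f^{n+m}$ with $(B\circ f^m)\lambda_m^{-1}\Gamma$, and of $A\circ f^n$ with $(B\circ f^{-m})\mu_m\Gamma$. In that notation $\lambda_m$ and $\mu_m$ are the $m$-step unstable and stable multipliers, and $\Gamma$ has bounded variation. The function $B$ ranges over a Banach space that must contain $C^1$ and the stable and unstable components of smooth vector fields. The required bound decays exponentially in both $m$ and $n$.

Take the space of bounded functions that are, on the attractor and for every $k$, within $O(2^{-ck})$ of a function of the symbols at times $-k,\dots,k$. It contains the required functions by Lemma~\ref{l:linear}. On $\ls$, the factor multiplying $\Gamma$ is within $C^{m+1}2^{-ck}$ of a step function with $O(4^{k+m})$ steps. Taking $k$ to be a small multiple of $n$, Theorem~\ref{t:mixing} bounds both correlations by $C^{m+1}2^{-cn}$ times the norms. They are also trivially bounded by $C\lambda^{-m}$ times the norms. A weighted geometric mean of these two bounds decays exponentially in $m$ and $n$.

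\section{Decomposition of response}\label{s:response}

\subsection{Decay of the susceptibility}

For $f,f_1,g\in\U$, and a vector field $V$ that is $C^2$ on each side of $\ls$, define
\[
\kappa_n(f,f_1,g;V)=\int\nabla(A\circ f^n)(f_1p)\cdot V(p)\,\dd\rho_g(p).
\]

\begin{proposition}\label{p:kappa}
$|\kappa_n(f,f_1,g;V)|\le C2^{-cn}\|A\|_{C^1}\|V\|_{C^2}$.
\end{proposition}
\begin{proof}
We may assume that $\rho_f(A)=0$ and that both norms are at most $1$.

First we allow weights in Theorem~\ref{t:mixing}. Let $\vartheta(u)$ be the slope of the leaf through $\gamma^-(u)$, and let $\varphi(u,\vartheta)$ be Lipschitz. By Lemma~\ref{l:linear}, both $u$ and $\vartheta(u)$ vary by $O(\lambda^{-l})$ on each of the at most $2^l$ intervals $J_l$. Approximate $\varphi$ by a step function, with $l$ a small multiple of $n$. With a smaller $c$, we obtain
\begin{equation}\label{eq:weighted}
\left|\int_J(A\circ f^n\circ\gamma^+)\,\varphi(u,\vartheta(u))\,\dd\rho_{g,\gamma^-}\right|\le C2^{-cn}\|\varphi\|_{\Lip}.
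\end{equation}

Apply Lemma~\ref{l:parts} on each leaf of $\rho_g$, with $G_{n+1}=f^n\circ f_1$ and the field $(Df_1)^{-1}V$. For $1\le k\le n/2$ this gives
\[
\kappa_n=-\int\!\!\int A\circ G_{n+1}\,\dd(\mathbf 1_I\psi_k)\,\dd\hat\sigma_g(I)+O(2^{-ck}).
\]
The measure $\dd(\mathbf 1_I\psi_k)$ has three parts. We estimate them in turn, with $k$ a small multiple of $n$.

\emph{The absolutely continuous part.} On each leaf it has a uniformly Lipschitz density on each of at most $2^k$ subintervals. The map $f_1$ sends these to unstable segments. By Proposition~\ref{p:segment} they contribute $O(2^k2^{-cn})$.

\emph{The interior jumps.} These lie on the common edges of the convex polygons on which the first $k$ symbols of the sequence $G_j$ are constant. There are at most $4^k$ edges. They are stable segments, and their endpoints carry no mass by Proposition~\ref{p:slices}c. Let $\gamma^-$ be an edge, and let $j<k$ be the first index at which the two adjacent words differ. Then $G_j\gamma^-$ lies in $\ls$. So $\gamma^+=G_{j+1}\gamma^-$ is affine and horizontal, with speed between $C^{-k}$ and $C^k$. Along the edge, the jump of $\psi_k$ is a uniformly Lipschitz function of position and slope. By \eqref{eq:slice}, the contribution of the edge has the form \eqref{eq:weighted}, with $n-j$ in place of $n$. The total is $O(C^k2^{-cn})$.

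\emph{The endpoints.} Apply \eqref{eq:endpoints}, with error $O(\lambda^{-k})$. For each $1\le j\le k$, split $\ls$ into at most $C^k$ intervals on which $\gamma^+(u)=f_1g^j(0,u)$ is affine and $\zeta_k(g^j(0,u))$ is constant. On each interval, $\gamma^+$ is unstable with speed between $C^{-1}$ and $C^k$. The weight multiplying $A\circ f^n\circ\gamma^+$ is a $C^k$-Lipschitz function of $u$ and $\vartheta(u)$. By \eqref{eq:weighted}, the total is $O(C^k2^{-cn})$.

Altogether $|\kappa_n|\le C(2^{-ck}+C^k2^{-cn})$, which decays exponentially if $k$ is a small enough multiple of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:formal}]
By invariance of $\rho_f$, the coefficient in \eqref{eq:kappa} equals $\kappa_n(f,f,f;X\circ f)$.
\end{proof}

\subsection{The true response}

\begin{proof}[Proof of Theorem~\ref{t:response}]
Let $f,g\in\U$ have parameters at distance $\eps$. Put $V=g-f$ and $f_s=f+sV$ for $0\le s\le1$. The family \eqref{eq:lozi} is affine in its parameters, so $f_s\in\U$ and $\|V\|_{C^2}\le C\eps$. By Proposition~\ref{p:segment}, $\rho_g(A\circ f^n)\to\rho_f(A)$. Since $\rho_g$ is $g$-invariant,
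\begin{equation}\label{eq:telescope}
\rho_g(A)-\rho_f(A)=\sum_{n\ge0}\rho_g(A\circ f^n\circ g-A\circ f^n\circ f)=\sum_{n\ge0}\int_0^1\kappa_n(f,f_s,g;V)\,\dd s .
\end{equation}
Differentiation in $s$ is legitimate because $s\mapsto f_sp$ moves horizontally, and so transversally to the singularities of $f^n$. Proposition~\ref{p:kappa} now gives the Lipschitz bound
\begin{equation}\label{eq:lipschitz}
|\rho_g(A)-\rho_f(A)|\le C\eps\|A\|_{C^1}.
\end{equation}

Let $\|A\|_{C^2}\le1$, and let $H_s=\nabla(A\circ f^n)\circ f_s\cdot V$. The function $H_0$ has $C^1$ norm at most $C^{n+1}\eps$ on each polygon on which the first $n+1$ symbols of $f$ are constant. Away from the $C^{n+1}\eps$-neighbourhood of the edges of these polygons, $|H_s-H_0|\le C^{n+1}\eps^2$. The edges are stable segments. So by Proposition~\ref{p:slices}a, their $\delta$-neighbourhood has measure at most $C^{n+1}\delta$, for both $\rho_f$ and $\rho_g$. Smooth $H_0$ at scale $\delta=\eps^{1/2}$ and apply \eqref{eq:lipschitz} to the smoothed function. This gives
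\[
|\kappa_n(f,f_s,g;V)-\kappa_n(f,f,f;V)|\le C^{n+1}\eps^{3/2}.
\]
By Proposition~\ref{p:kappa}, the same difference is at most $C2^{-cn}\eps$. Use the first bound for $n$ up to a small multiple of $\log(1/\eps)$, and the second for larger $n$. Then \eqref{eq:telescope} yields
\[
\Big|\rho_g(A)-\rho_f(A)-\sum_{n\ge0}\kappa_n(f,f,f;g-f)\Big|\le C\eps^{1+\alpha}
\]
for some $\alpha>0$, uniformly in $f,g\in\U$.

The series is linear in the difference of the parameters. A first-order expansion with this uniform remainder shows that the response is locally $C^{1+\alpha}$ in the interior of $\U$, with the stated derivative. Finitely many such balls cover any compact subset of $\mathcal P$.

Finally, let $A\in C^1$, and approximate it in $C^1(\overline\Q)$ by $C^2$ functions. By Proposition~\ref{p:kappa} the derivatives of the responses converge uniformly on $\U$. So the response of $A$ is $C^1$, with derivative given by the same series.
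\end{proof}

\appendix
\section{Proofs of the counting lemmas}

\subsection{Proof of Lemma~\ref{l:growth}}

We give the symbol $+$ to points with $x=0$.

(a) For $k$ steps, all the orbits stay within $\delta_0$ of any one of them. Their symbols can differ from those of this reference orbit only when it has $|x_j|\le\delta_0$. By \eqref{eq:nodouble} this cannot happen at two consecutive times, except possibly at one end. So there are at most $C2^{k/2}$ words.

(b) The points of $I$ that follow a given word of length $k$ and stay in $\Q$ form an interval, which we call a piece. Let $Z_k$ be the sum of the inverse expansions of the pieces. By \eqref{eq:nodouble} there is $\delta_1>0$ such that a piece whose image is shorter than $\delta_1$ has at most two descendants two steps later. Any other piece has at most four, and its inverse expansion is at most its length divided by $\delta_1$. Hence
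\[
Z_{k+2}\le2\lambda^{-2}Z_k+4|I|/\delta_1 ,
\]
and $2\lambda^{-2}<1$ gives the claim.

(c) Call a word allowed if an $f$-orbit in $\Q$ follows it. The starting points of such orbits form a convex set. If both one-letter left extensions of $w'$ are allowed, then the set for $w'$ contains points with $y\ge0$ and points with $y<0$. So it meets the unstable segment $I_0=\{y=0\}\cap\Q$.

An allowed word of length $k\ge1$ is specified by its longest proper suffix that has two allowed left extensions, together with the letter preceding that suffix. Indeed, all further extensions to the left are forced. By (b),
\[
\sum_w\Lambda_w^{-1}\le C\sum_{j<k}\lambda^{-(k-j)}Z_j(I_0)\le C .
\]
A word $w$ of $\check g$ is the reverse of a word $w^*$ of $g$, and $\mu_w\asymp\Lambda_{w^*}^{-1}$. This gives the second bound. \qed

\subsection{Proof of Lemma~\ref{l:complexity}}

The zeros in question lie on the lines $\{x\circ f_w=0\}$ with $|w|<K$. By Lemma~\ref{l:linear}b, the directions of these lines differ pairwise by at least some $c_K>0$. Let $\mathcal V$ be the set of their pairwise intersections. For a large $M_0$, let $\RR$ consist of the integers within $M_0$ of one of the finite numbers $-\log|x(f^jv)|$, where $v\in\mathcal V$ and $j<K$. The size of $\RR$ is bounded in terms of $K$ and $M_0$.

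Suppose $\lfloor-\log|I|\rfloor\notin\RR$. If $I$ meets at most one of the lines, there is at most one zero. Otherwise some $v\in\mathcal V$ lies within $C_K|I|$ of $I$. For each $j<K$, the number $|x(f^jv)|$ is either at least $2^{M_0-1}|I|$ or at most $2^{1-M_0}|I|$.

In the first case, $f$ is affine on a ball about $f^jv$ that contains $f^jI$, and $x\circ f^j$ has no zero on $I$. In the second case,
\[
f(f^jv+\xi)=f^{j+1}v+(-a|\xi_1|+b\xi_2,\ \xi_1)+O(2^{-M_0}|I|).
\]
Composing these formulae, for $v+\xi\in I$ we have
\[
f^j(v+\xi)=f^jv+L_j(\xi)+O_K(2^{-M_0}|I|),
\]
where $L_j$ is a positively homogeneous, piecewise linear homeomorphism of the plane. The set $L_j^{-1}(\ls)$ consists of two stable rays, and $L_j^{-1}$ is $C_K$-Lipschitz. So in the second case, the zeros of $x\circ f^j$ on $I$ lie within $O_K(2^{-M_0}|I|)$ of two stable rays starting at $v$. As $I$ is unstable, they lie in two intervals of length $O_K(2^{-M_0}|I|)$. It remains to take $M_0$ large in terms of $K$ and $\theta$. \qed

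\end{document}
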